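```latex
\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\ff}{\varphi}
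\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\allowdisplaybreaks
\title[Fluctuations of multi-matrix models]
{Fluctuations of Multi-Matrix Models\\ at Arbitrary Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the global fluctuations of unitary, and of confined
Hermitian, multi-matrix models with no smallness or convexity
assumption on the potential. We show that, along subsequences, every
such model is a mixture of phases in which each trace is either
asymptotically Gaussian or has unbounded fluctuations. One formula,
involving only the potential and the first order limit, decides
between the two cases and gives the covariance. For almost every
unitary potential the second case does not occur, and the
fluctuations of the model itself are the sum of this Gaussian family
and an independent conserved part, which generalizes the filling
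fractions of one-matrix models. We also settle the universality
question of Mingo, \'Sniady and Speicher: for two or more matrices,
distinct polynomial models never have the same limiting covariance,
nor even comparable ones.
\end{abstract}
\maketitle

\section{Introduction}

Second order freeness was introduced by Mingo and Speicher \cite{MS}
to describe how traces of large random matrices fluctuate. Mingo,
\'Sniady and Speicher \cite{MSS} showed that it governs Haar
unitaries and, more generally, independent unitarily invariant
ensembles. The question behind their work, however, concerned
matrices which interact. Given a self-adjoint non-commutative
polynomial $V$, consider $d$ matrices of size $N$, unitary or
Hermitian, with the joint distribution
\begin{equation}\label{model}
d\mu_N(X)=\frac1{\mathcal Z_N}
\exp\{-N\Tr V(X_1,\dots,X_d)\}\,dX .
\end{equation}
For one Hermitian matrix whose spectrum fills an interval, Johansson
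\cite{J} proved that traces are asymptotically Gaussian, with a
covariance that depends only on the interval. How much of this
survives for $d\ge2$? It is shown in \cite{MSS} that the covariance
is no longer universal among potentials of the form
$V_1(X_1)+V_2(X_2)$, for which the matrices are still independent.

Central limit theorems and $1/N$ expansions for interacting matrices
were later obtained by Guionnet and Maurel-Segala \cite{GM} for small
perturbations of the Gaussian potential, and by Guionnet and Novak
\cite{GN} for small perturbations of Haar measure. For recent work
see Parraud and Schnelli \cite{PS} and Jekel, Nikitopoulos and
Parraud \cite{JNP}. As far as we know, all results in the literature
need a small or convex potential, or a reduction of the model to a
gas of eigenvalues as in \cite{BGK}. Some restriction is natural,
since the central limit theorem fails already for one matrix with
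several cuts. There the numbers of eigenvalues in the cuts, the
\emph{filling fractions}, contribute a discrete term, and Gaussian
behaviour is restored only when they are fixed \cite{BDE,Sh,BG}.

Our aim is to show that this last picture is valid for every
multi-matrix model: \emph{once the quantities conserved by the
Langevin dynamics are fixed, every bounded fluctuation is Gaussian}.
In the unitary case nothing is assumed on the polynomial $V$, so that
for instance Yang--Mills theory on a finite lattice is included at
every 't~Hooft coupling. In the Hermitian case we assume only that
the matrices stay bounded. There are two main results.

\vskip2.5pt
\noindent\P\
The form of the fluctuations is universal. To each first order limit
$\tau$ we attach a non-negative self-adjoint operator $K_\tau$, and
the covariance
$$C_\tau(P,Q)=\la DP,K_\tau^{-1}DQ\ra_\tau ,$$
where $D$ is the cyclic gradient. If $C_\tau(P,P)$ is infinite, the
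fluctuations of $\Tr P$ are unbounded. Otherwise $\Tr P$ is,
asymptotically, the sum of a Gaussian variable with this variance and
an independent observable whose gradient vanishes. Conditioning on
the latter gives a central limit theorem (Theorem~\ref{main}). For
almost every unitary potential all variances are finite
(Theorem~\ref{generic}). When the traces have bounded fluctuations,
the conserved part is absent exactly if they decorrelate under the
dynamics in a time independent of $N$ (Theorem~\ref{regular}).

\vskip2.5pt
\noindent\P\
The covariance itself is as far from universal as it could be. Let
$d\ge2$. If the limiting covariance of one polynomial model is
bounded by a constant multiple of that of another, then the two
models coincide for every $N$ (Theorem~\ref{rigid}). In particular,
no other model has the fluctuations of independent Gaussian matrices,
or of independent Haar unitaries.

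\vskip2.5pt
Two things are not proved here. We do not identify the distribution
of the conserved part when it is present. Nor do we show that
(\ref{model}) has a large $N$ limit along the full sequence. Even for
the free energy this is an open problem (see \cite{Je}), and it is
the reason for the subsequences in our statements.

Like \cite{J,GM,GN} we start from the loop equations, which we use in
the manner of Stein's method, as is done for one matrix in
\cite{LLW}. The proofs in \cite{GM,GN} invert the linearized loop
equation in a Banach norm, and this requires a small potential. We
prove instead that it is essentially self-adjoint, which needs no
hypothesis. The resulting covariance formula and its approximation
by resolvents are in the spirit of \cite{HS,KV}. On the microscopic
scale, Bourgade and Huang \cite{BH} have shown that loop equations
determine the statistics completely. Our first result says how much
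they determine on the global scale. The second result rests on a
spectral gap found by Dabrowski \cite{Da}.

Section 2 sets up the models and introduces their phases. Section 3
contains the central limit theorem and its consequences. In Section 4
we recover the model from its fluctuations.

\section{Preliminaries}

\subsection{Non-commutative functions and their derivatives}

We treat two cases together. In case (U), $\cP$ is the group
$*$-algebra of the free group on $X_1,\dots,X_d$. In case (H), $\cP$
is the $*$-algebra of polynomials in self-adjoint non-commuting
variables $X_1,\dots,X_d$. In both cases the (reduced) words $w$ form
a basis, and $|w|$ denotes the length. For $R\ge1$ put
$$\Big\|\sum_w c_ww\Big\|_R=\sum_w|c_w|R^{|w|}.$$
Let $\cA$ be the algebra of series for which all these norms are
finite. Tensor powers of $\cA$ are completed in the same way.

We write $p\cdot(a\otimes b)\cdot q=pa\otimes bq$. Let
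$\partial_j:\cA\to\cA\otimes\cA$ be the continuous derivation with
$\partial_jX_k=0$ for $k\neq j$ and
$$\partial_jX_j=i\,1\otimes X_j\ \text{ in case (U)},\qquad
\partial_jX_j=1\otimes1\ \text{ in case (H)}.$$
Suppressing the sum, we write $\partial_jx=x_{(1)}\otimes x_{(2)}$.
Then $\partial_j(x^*)=x_{(2)}^*\otimes x_{(1)}^*$. The cyclic
gradient $D=(D_1,\dots,D_d)$ is given by $D_jx=x_{(2)}x_{(1)}$. It
vanishes on commutators and commutes with the involution.

A \emph{law} is a tracial state $\tau$ on $\cP$ such that
$|\tau(w)|\le R^{|w|}$ for some $R\geq1$ and all $w$. It extends to
$\cA$, which acts by bounded operators on $L^2(\tau)$. We write
$\|x\|_\tau=\tau(x^*x)^{1/2}$, so that $\|x\|_\tau\le\|x\|_R$. A
\emph{field} is a $d$-tuple $\xi$ of self-adjoint elements of $\cA$.
We put
$$\xi\cdot\eta=\sum_j\xi_j\eta_j,\qquad
\la\xi,\eta\ra_\tau=\tau(\xi\cdot\eta),$$
and denote by $\cH_\tau$ the real Hilbert space obtained from the
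fields with this inner product.

\subsection{Multi-matrix models}

Let $\Omega_N$ be the space of $d$-tuples of unitary, respectively
Hermitian, $N\times N$ matrices, and $dX$ its Haar, respectively
Lebesgue, measure. As usual $\tr=N^{-1}\Tr$. We write $\EE$ for the
expectation under the measure $\mu_N$ of (\ref{model}), and $\EE_\nu$
for that under another measure $\nu$.

\begin{definition}
In case (U) a \emph{potential} is any self-adjoint $V\in\cA$. In case
(H) it is a self-adjoint $V\in\cP$ such that $\mu_N$ exists, has all
moments, and satisfies, for some $R$ and all $j$ and $k$,
\begin{equation}\label{confined}
\limsup_{N\to\infty}\EE\tr X_j^{2k}\le R^{2k}.
\end{equation}
\end{definition}

Conditions on non-convex polynomials which keep the matrices bounded
can be found in \cite{GM2}.

A tuple $H$ of Hermitian matrices defines a tangent vector at
$X\in\Omega_N$, by the curve $(e^{itH_j}X_j)_j$ in case (U) and
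$X+tH$ in case (H). The gradient $\nabla F$ of a smooth function is
the tuple of matrices for which the derivative of $F$ in the
direction $H$ is $\Tr(H\cdot\nabla F)$. Thus $\nabla\Tr P=DP$. For
tuples of matrices we put $\la H,H'\ra=\tr(H\cdot H')$ and
$|H|^2=\sum_j\tr(H_j^*H_j)$. The closure of the form
$$\cE(F)=\EE|\nabla F|^2$$
is the Dirichlet form of the matrix Langevin dynamics. We denote its
semigroup on $L^2(\mu_N)$ by $Q_t$. The spectral theorem gives
\begin{equation}\label{semigroup}
\|Q_tF-F\|_{L^2}^2\le t\,\cE(F),\qquad
\cE(Q_tF)\le t^{-1}\|F\|_{L^2}^2 .
\end{equation}

\subsection{Phases}

Normalized traces need not concentrate under $\mu_N$, since several
equilibria may coexist. We therefore work with measures that satisfy
the same integration by parts formula as $\mu_N$, up to a vanishing
error. From now on $N$ runs through an arbitrary infinite set of
integers.

\begin{definition}
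A \emph{phase} of $V$ with law $\tau$ is a sequence of probability
measures $\nu_N=\psi_N^2\,\mu_N$, with each $\psi_N$ real, smooth and
bounded, such that
$$\cE(\psi_N)\to0\qquad\text{and}\qquad
\EE_{\nu_N}|\tr P-\tau(P)|^2\to0\quad(P\in\cP).$$
A sequence of smooth functions $F_N$ is \emph{frozen} in this phase
if $\EE_{\nu_N}|\nabla F_N|^2\to0$.
\end{definition}

Since $|\tr P|^{2k}\le\tr(P^*P)^k$, normalized traces then converge
in every $L^p(\nu_N)$, $p<\infty$. If $\mu_N$ has a deterministic
first order limit, it is itself a phase. In that case
(\ref{semigroup}) shows that frozen observables are asymptotically
conserved by the dynamics. The example to keep in mind is the
smoothed number of eigenvalues in one of several cuts.

We say that $(\nu_N)$ is a \emph{mixture} of phases of some kind if,
along a subsequence, $\nu_N=\int\nu_N^\omega\,d\mathbb P(\omega)$ on
a probability space not depending on $N$, and $(\nu_N^\omega)_N$ is a
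phase of this kind for almost every $\omega$. We shall produce
mixtures by conditioning on noisy observations, a device familiar
from stochastic localization \cite{EM}.

\begin{lemma}\label{condition}
Let $X$ have distribution $\nu=\psi^2\mu_N$, with $\psi$ smooth and
bounded. Let $F:\Omega_N\to\RR^k$ be smooth, and let
$y=F(X)+\sigma g$, where $\sigma>0$ and $g$ is an independent standard
Gaussian vector. The conditional distribution of $X$ given $y$ is
$\nu^y=\psi_y^2\mu_N$, with $\psi_y$ smooth and bounded. If $\Av$
denotes the expectation over $y$, then
$$\Av\cE(\psi_y)=\cE(\psi)+\frac1{4\sigma^2}
\sum_{l=1}^k\EE_\nu|\nabla F_l|^2,\qquad
\Av\EE_{\nu^y}|F_l-y_l|^2=\sigma^2 .$$
\end{lemma}

\begin{proof}
Let $\gamma$ and $p$ be the densities of $\sigma g$ and $y$. Then
$\psi_y=\psi\sqrt{\gamma(y-F)/p(y)}$, and
$$p(y)|\nabla\psi_y|^2=\gamma(y-F)\,\Big|\nabla\psi+
\frac{\psi}{2\sigma^2}\sum_l(y_l-F_l)\nabla F_l\Big|^2 .$$
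On integrating over $y$ the mixed terms vanish, which gives the first
formula. The second holds because $y-F=\sigma g$.
\end{proof}

\begin{proposition}\label{phases}
For every potential, and along every sequence of $N$, $(\mu_N)$ is a
mixture of phases.
\end{proposition}

\begin{proof}
Let $P_1,P_2,\dots$ be a basis of the self-adjoint polynomials. Apply
Lemma~\ref{condition} with $\psi=1$, $\sigma=N^{-1/2}$ and
$F=(\tr P_l)_{l\le k}$. As $\cE(\tr P_l)=O(N^{-2})$, we have
$\Av\cE(\psi_y)\to0$ if $k=k(N)$ tends to infinity slowly enough. The
vectors $y=y^N$, padded with zeros, are tight in $\RR^{\mathbb N}$.
By Skorokhod's theorem we can realize a subsequence of them on one
probability space so that they converge almost surely, to $y^\infty$
say. Along a further subsequence, $\cE(\psi_y)$ and all the
quantities $\EE_{\nu^y}|\tr P_l-y_l|^2$ tend to zero almost surely.
So $\tau(P_l)=y^\infty_l$ defines a random tracial state, which is
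the limit of the normalized traces under $\nu^y$.

In case (H) we must check that $\tau$ is a law. By Fatou's lemma and
(\ref{confined}), the mean of $\tau(X_j^{2k})$ is at most $R^{2k}$.
Since $\tau(X_j^{2k})^{1/2k}$ increases with $k$, it is almost surely
at most $R$. H\"older's inequality gives $|\tau(w)|\le R^{|w|}$.
\end{proof}

\subsection{Second order limit distributions}

\begin{definition}
The model is \emph{regular} along a sequence of $N$ if $\EE\tr P$
converges for every $P\in\cP$, and the centered traces
$\Tr P-\EE\Tr P$ converge jointly in distribution, each of their
moments remaining bounded. We then write
$$\tau(P)=\lim\EE\tr P,\qquad \ff_2(P,Q)=\lim\Cov(\Tr P,\Tr Q).$$
\end{definition}

In a regular model $(\mu_N)$ is a phase. The matrices have a
\emph{second order limit distribution} in the sense of \cite{MSS} if
and only if the model is regular and the limit family is Gaussian.

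\section{Gaussian fluctuations for multi-matrix models}

\begin{notation}
For a potential $V$ and a law $\tau$ we put
$$A_j=(\id\otimes\tau)\partial_j,\qquad
B_j=(\tau\otimes\id)\partial_j,$$
so that $(A_jx)^*=B_j(x^*)$. For $\xi\in\cA^d$ let
$$\Xi_\tau\xi=\xi\cdot DV-\sum_j(A_j+B_j)\xi_j,\qquad
K_\tau\xi=D\,\Xi_\tau\xi .$$
If $\xi$ is a field, then $\Xi_\tau\xi$ is self-adjoint up to
commutators, so $K_\tau\xi$ is a field. For a polynomial field $\xi$
we define a real function on $\Omega_N$ by
$$S_\xi=\Tr(\xi\cdot DV)-\frac1N\sum_j
(\Tr\otimes\Tr)(\partial_j\xi_j).$$
\end{notation}

By the product rule, $\nabla S_\xi$ at a point $X$ is given by the
formula for $K_\tau\xi$, with $\tau$ replaced by
$P\mapsto\tr P(X)$. Only finitely many normalized traces enter in
this replacement. Hence in a phase with law $\tau$ we have
\begin{equation}\label{gradS}
\EE_{\nu_N}|\nabla S_\xi-K_\tau\xi|^2\to0 .
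\end{equation}

\begin{lemma}\label{stein}
Let $\xi$ be a polynomial field. For $F$ in the domain of $\cE$,
\begin{equation}\label{ibp}
\EE(FS_\xi)=\EE\la\xi,\nabla F\ra .
\end{equation}
Let $\nu=\psi^2\mu_N$ be a probability measure with $\psi$ smooth,
bounded and of finite energy, and put $c=(\EE_\nu|\xi|^2)^{1/2}$. For
smooth $F$ with $|F|\le1$ and $\EE_\nu|\nabla F|^2<\infty$, and for
every $h\in\RR$, we have
\begin{equation}\label{ibp2}
\big|\EE_\nu(FS_\xi)-\EE_\nu\la\xi,\nabla F\ra\big|
\le2c\,\cE(\psi)^{1/2}
\end{equation}
and
\begin{multline}\label{char}
\big|\EE_\nu(Fe^{iS_\xi})-e^{-h/2}\EE_\nu F\big|\\
\le e^{|h|}\Big(\EE_\nu\big|\la\xi,\nabla S_\xi\ra-h\big|
+c\,(\EE_\nu|\nabla F|^2)^{1/2}+2c\,\cE(\psi)^{1/2}\Big).
\end{multline}
\end{lemma}

\begin{proof}
Regard $\xi$ as a vector field on $\Omega_N$. For a basis
$(H_\alpha)$ of the Hermitian matrices which is orthonormal for
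$\Tr$, we have $\sum_\alpha\Tr(H_\alpha aH_\alpha b)=\Tr a\Tr b$. The
vector fields given by constant tuples preserve $dX$. So the
divergence of $\xi$ with respect to $dX$ is
$\sum_j(\Tr\otimes\Tr)(\partial_j\xi_j)$, and its divergence with
respect to $\mu_N$ is $-NS_\xi$. This gives (\ref{ibp}) for smooth
$F$ of compact support, and then on the whole domain, because $S_\xi$
and $|\xi|$ are in $L^2(\mu_N)$. Applying (\ref{ibp}) to $F\psi^2$
and using the Cauchy--Schwarz inequality, we get (\ref{ibp2}).

Let $g(t)=\EE_\nu(Fe^{itS_\xi})$. By (\ref{ibp2}) for the function
$Fe^{itS_\xi}$, the quantity $|g'(t)+thg(t)|$ is bounded on $[0,1]$
by the bracket in (\ref{char}). Integrating the derivative of
$e^{ht^2/2}g(t)$ gives the claim.
\end{proof}

\begin{proposition}\label{operator}
Let $(\nu_N)$ be a phase of $V$ with law $\tau$.
\begin{enumerate}
\item For each polynomial field $\xi$, $S_\xi$ converges in
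distribution to a centered Gaussian variable of variance
$\la\xi,K_\tau\xi\ra_\tau$.
\item The law $\tau$ solves the loop equation
\begin{equation}\label{loop}
(\tau\otimes\tau)(\partial_jx)=\tau(x\,D_jV)
\qquad(x\in\cA,\ 1\le j\le d).
\end{equation}
\item $K_\tau$ defines a non-negative operator in $\cH_\tau$, which is
essentially self-adjoint on the polynomial fields.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $h=\la\xi,K_\tau\xi\ra_\tau$. By (\ref{gradS}),
$\la\xi,\nabla S_\xi\ra\to h$ in $L^1(\nu_N)$. So (\ref{char}),
applied to $t\xi$ and $F=1$, gives
$\EE_{\nu_N}e^{itS_\xi}\to e^{-ht^2/2}$. This forces $h\ge0$ and
proves (1). In particular $S_\xi/N\to0$ in probability, which is (2).

Two polynomial fields $\xi,\eta$ act on $\cP$ as $*$-derivations.
Their Lie bracket as vector fields is therefore again a polynomial
field $[\eta,\xi]$, not depending on $N$. The formula for the
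divergence of a bracket reads
$$\la\eta,\nabla S_\xi\ra-\la\xi,\nabla S_\eta\ra
=N^{-1}S_{[\eta,\xi]}.$$
In the limit we obtain
$\la\eta,K_\tau\xi\ra_\tau=\la\xi,K_\tau\eta\ra_\tau$. As $K_\tau$ is
continuous on $\cA^d$, it is symmetric and non-negative on all
fields. Symmetry shows that it maps null fields to null fields, so it
is an operator in $\cH_\tau$. By continuity, its restriction to
polynomial fields has the same closure.

We now use the following theorem \cite[Theorem X.40]{RS}: a
semibounded symmetric operator $K$ is essentially self-adjoint if it
has a total set of vectors $\xi$ for which
$\sum_k\|K^k\xi\|t^k/(2k)!$ converges for some $t>0$. Choose $R_0$
with $|\tau(w)|\le R_0^{|w|}$. For $R\ge R_0$ and $\epsilon>0$, each
of $A_jx$, $B_jx$ and $D_jx$ has $\|\cdot\|_R$-norm at most
$$\sum_w|c_w|\,|w|\,R^{|w|}\le\epsil\|x\|_{Re^\epsilon},
\qquad x=\sum_wc_ww .$$
Therefore
$\|K_\tau\xi\|_R\le C\epsilon^{-2}\|\xi\|_{Re^{2\epsilon}}$ whenever
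$R_0\le R<Re^{2\epsilon}\le eR_0$, where the norm of a tuple is the
sum of the norms of its entries. Using this $k$ times with
$\epsilon=1/(2k)$ we get
$$\|K_\tau^k\xi\|_\tau\le(4Ck^2)^k\|\xi\|_{eR_0}.$$
Since $(2k)!\ge(2k/e)^{2k}$, the theorem applies to the
complexification of $K_\tau$.
\end{proof}

\begin{definition}
Write $K_\tau$ also for the closure. For self-adjoint $P\in\cP$, let
$m_P$ be the spectral measure of $K_\tau$ at the vector $DP$, and put
\begin{equation}\label{cov}
C_\tau(P,P)=\int\frac{dm_P(\lambda)}{\lambda}
=\sup_\xi\big(2\la\xi,DP\ra_\tau-\la\xi,K_\tau\xi\ra_\tau\big)
\in[0,\infty].
\end{equation}
The supremum is over polynomial fields. The two expressions agree by
the spectral theorem, because these fields are a core. Let $\cP_\tau$
be the real vector space of those $P$ for which (\ref{cov}) is
finite, and define on it
$$C_\tau(P,Q)=\la K_\tau^{-1/2}DP,K_\tau^{-1/2}DQ\ra_\tau .$$
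A phase with law $\tau$ is called \emph{Gaussian} if, for suitable
constants $a_N(P)$, the family $(\Tr P-a_N(P))_{P\in\cP_\tau}$
converges in distribution to the centered Gaussian family with
covariance $C_\tau$.
\end{definition}

We can now state the central limit theorem. Together with
Proposition~\ref{phases}, it applies to every model.

\begin{theorem}\label{main}
Let $V$ be any potential and $(\nu_N)$ any phase of $V$, with law
$\tau$.
\begin{enumerate}
\item There are smooth real functions $G^N_P$ and $Z^N_P$, linear in
$P\in\cP_\tau$, with
$$\Tr P=G_P^N+Z_P^N,$$
such that $(Z_P^N)$ is frozen and
\begin{equation}\label{indep}
\EE_{\nu_N}\big(F_Ne^{iG^N_P}\big)
-e^{-C_\tau(P,P)/2}\,\EE_{\nu_N}F_N\to0
\end{equation}
for every uniformly bounded frozen sequence $(F_N)$. Thus the $G_P^N$
converge to a Gaussian family with covariance $C_\tau$, which is
asymptotically independent of all frozen observables.
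\item $(\nu_N)$ is a mixture of Gaussian phases with law $\tau$.
\item If $P$ is self-adjoint and $P\notin\cP_\tau$, then for every
$L$
$$\sup_{a\in\RR}\nu_N\big(|\Tr P-a|\le L\big)\to0 .$$
\end{enumerate}
\end{theorem}

\begin{proof}
We write $K=K_\tau$ and $\nu=\nu_N$.

1) Let $P\in\cP_\tau$ and $\eta_\epsilon=(K+\epsilon)^{-1}DP$. By the
spectral theorem, $K\eta_\epsilon\to DP$ and
$K^{1/2}\eta_\epsilon\to K^{-1/2}DP$ as $\epsilon\to0$. By
Proposition~\ref{operator}(3) there are therefore polynomial fields
$\xi_n^P$ with
\begin{equation}\label{approx}
K\xi_n^P\to DP,\qquad K^{1/2}\xi_n^P\to K^{-1/2}DP
\qquad\text{in }\cH_\tau .
\end{equation}
Choose them for a basis $P_1,P_2,\dots$ of $\cP_\tau$, extend
linearly, and write $S_n^P=S_{\xi_n^P}$. For fixed $m$ and $n$, as
$N\to\infty$,
$$\EE_\nu|\nabla(\Tr P-S_n^P)|^2\to\|DP-K\xi_n^P\|_\tau^2$$
by (\ref{gradS}), and $S_n^P-S_m^P$ tends to a centered Gaussian
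variable of variance $\|K^{1/2}(\xi_n^P-\xi_m^P)\|_\tau^2$. Put
$G_P^N=S^P_{n(N)}$ and $Z_P^N=\Tr P-G_P^N$. If $n(N)\to\infty$ slowly
enough, then $(Z_P^N)$ is frozen and
\begin{equation}\label{cauchy}
\lim_{m\to\infty}\limsup_{N\to\infty}
\EE_\nu\min\big(1,|G_P^N-S_m^P|\big)=0 .
\end{equation}
A diagonal choice achieves this for all $P_l$, and hence for all
$P\in\cP_\tau$. For fixed $m$, (\ref{char}) gives (\ref{indep}) with
$S_m^P$ in place of $G_P^N$ and $h_m=\la\xi_m^P,K\xi_m^P\ra_\tau$ in
place of $C_\tau(P,P)$. Now let $m\to\infty$ and use (\ref{approx})
and (\ref{cauchy}).

2) We condition on the frozen parts. Choose $k=k(N)$ exhausting the
basis, and $\sigma=\sigma(N)\to0$, both so slowly that
$$\sigma^{-2}\sum_{l\le k}\EE_\nu|\nabla Z^N_{P_l}|^2\to0,$$
and apply Lemma~\ref{condition} to $F=(Z^N_{P_l})_{l\le k}$. Then
\begin{equation}\label{stillphase}
\Av\cE(\psi_y)\to0,\qquad
\Av\EE_{\nu^y}|\tr w-\tau(w)|^2\to0\quad\text{for all words }w.
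\end{equation}
For $P=\sum_lt_lP_l$ put $y_P=\sum_lt_ly_l$, which is defined for
large $N$. Apply (\ref{char}) to $\nu^y$, with $\xi=\xi_m^P$,
$h=h_m$ and the function $1$, and average over $y$. Since
$\Av\nu^y=\nu$, the Cauchy--Schwarz inequality and
(\ref{stillphase}) give
$$\Av\big|\EE_{\nu^y}e^{iS_m^P}-e^{-h_m/2}\big|\to0 .$$
Moreover $\Av\EE_{\nu^y}|Z_P^N-y_P|^2=O(\sigma^2)$. Together with
(\ref{cauchy}) this yields
\begin{equation}\label{condclt}
\Av\big|\EE_{\nu^y}e^{i(\Tr P-y_P)}-e^{-C_\tau(P,P)/2}\big|\to0 .
\end{equation}
By dominated convergence, (\ref{condclt}) remains true after
integration over $(t_1,\dots,t_r)$ against the standard Gaussian
measure $\gamma_r$, for each $r$.

Realize the observations $y=y^N$ on a product space. Along a
subsequence, these countably many integrals and the quantities in
(\ref{stillphase}) tend to zero almost surely. Convergence in
$L^1(\gamma_r)$ of characteristic functions to a characteristic
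function implies weak convergence. So $(\nu^y)$ is almost surely a
Gaussian phase with law $\tau$.

3) Let $b>0$. As the supremum in (\ref{cov}) is infinite, there is a
polynomial field with $\la\xi,DP\ra_\tau=1$ and
$\la\xi,K\xi\ra_\tau\le b^2$. We have $|s|\le b+s\tanh(s/b)$, so
(\ref{ibp2}) with $F=\tanh(S_\xi/b)$ gives
$\limsup\EE_\nu|S_\xi|\le2b$. Now apply (\ref{ibp2}) to
$F=\frac2\pi\arctan(\Tr P-a)$. Since $\la\xi,DP\ra\to1$ in
$L^1(\nu)$, we obtain
$$\limsup_{N\to\infty}\ \sup_a\
\EE_\nu\frac1{1+(\Tr P-a)^2}\le\pi b .$$
As $b$ is arbitrary, the claim follows.
\end{proof}

\begin{remark}
Take $V=0$ in case (U), so that $\tau$ is the canonical trace of the
free group. For a cyclically reduced word $w$, only those terms of
$\Xi_\tau Dw$ survive in which $\tau$ is applied to the empty word.
They add up to the sum of the $|w|$ cyclic rotations of $w$. Hence
$K_\tau Dw=|w|\,Dw$. For non-trivial cyclically reduced words, the
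bilinear extension of $C_\tau$ is thus
$C_\tau(w,v)=\tau(Dw\cdot Dv)/|w|$, which is the number of rotations
taking $v$ to $w^{-1}$. This is the covariance found in \cite{DS} for
one matrix, and in \cite{MSS,Rad} for several.
\end{remark}

We return to the measures $\mu_N$ themselves. In the regular case the
frozen part is exactly what the dynamics fails to forget.

\begin{theorem}\label{regular}
Suppose that the model is regular along a sequence of $N$. Then every
self-adjoint polynomial belongs to $\cP_\tau$, and the centered
traces converge, jointly and with all moments, to $G_P+Z_P$. Here $G$
is a centered Gaussian family with covariance $C_\tau$, the family
$Z$ is independent of $G$, and
\begin{equation}\label{memory}
\Var Z_P=\lim_{t\to\infty}\limsup_{N\to\infty}\Var(Q_t\Tr P).
\end{equation}
In particular, the matrices have a second order limit distribution
with $\ff_2=C_\tau$ if and only if the right hand side of
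\textup{(\ref{memory})} vanishes for all $P$.
\end{theorem}

\begin{proof}
The first assertion follows from Theorem~\ref{main}(3). Put
$\widetilde Z_P^N=Z_P^N-\EE\Tr P$. Using (\ref{indep}) with
$F_N=\exp(i\widetilde Z^N_P)$, we see that the characteristic
function of $\widetilde Z^N_P$ converges to that of the limit of the
centered trace, divided by a Gaussian factor. So the family
$\widetilde Z^N$ converges in distribution, to $Z$ say. Taking
$F_N=\exp(i\widetilde Z^N_Q)$ for arbitrary $Q$ shows that $G$ and
$Z$ are independent. Hence $\Var Z_P=\ff_2(P,P)-C_\tau(P,P)$.

Let $W=\Tr P-\EE\Tr P$ and $Y_n=W-S_n^P$. All norms below are those
of $L^2(\mu_N)$. By (\ref{ibp}), as $N\to\infty$,
\begin{align*}
\|Y_n\|^2&\to\ff_2(P,P)-2\la\xi_n^P,DP\ra_\tau
+\la\xi_n^P,K_\tau\xi_n^P\ra_\tau,\\
\|S_\xi\|^2&\to\la\xi,K_\tau\xi\ra_\tau .
\end{align*}
The first limit tends to $\Var Z_P$ as $n\to\infty$. By (\ref{ibp})
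and (\ref{semigroup}),
$$\|Q_tS_m^P\|^2=\EE\la\xi_m^P,\nabla Q_{2t}S_m^P\ra\le c_mt^{-1/2},$$
with $c_m$ independent of $N$. Therefore
$$\|Q_tW-Y_n\|\le c_m^{1/2}t^{-1/4}+\|S_n^P-S_m^P\|
+\big(t\,\cE(Y_n)\big)^{1/2}.$$
Let $N$, $n$, $t$ and $m$ tend to infinity, in this order. By
(\ref{gradS}) and (\ref{approx}) the right hand side tends to zero,
and (\ref{memory}) follows.
\end{proof}

\begin{remark}
If the $\mu_N$ satisfy a Poincar\'e inequality $\Var F\le c\,\cE(F)$
with $c$ independent of $N$, then (\ref{memory}) vanishes. In general
$Z$ cannot be omitted. Traces in a one-matrix model with two cuts
have limits which are not Gaussian \cite{Sh,BG}, and adjoining
independent matrices gives such examples for every $d$. Moreover,
multiplying $\mu_N$ by the square of a smooth compactly supported
function of $\widetilde Z^N_P$, not vanishing almost surely in the
limit, gives after normalization another phase with the same law. So
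when $Z$ is not zero, its distribution varies among the phases with
law $\tau$, whereas that of $G$ does not.
\end{remark}

Regularity can fail at a phase transition. We now show that this is
exceptional, by the averaging over coupling constants which is
standard in the theory of spin glasses \cite{Pa}.

Consider case (U). Let $V_0$ be any potential, and let $(P_l)$ be a
finite or infinite sequence of self-adjoint polynomials with
$\|P_l\|_1\le1$. Let $\epsilon_l>0$ be numbers, as small as we like,
with $\sum_l\epsilon_l\|P_l\|_R<\infty$ for all $R$. Put
$$V_\theta=V_0+\sum_l\theta_lP_l,$$
where the $\theta_l$ are independent and uniformly distributed on
$[-\epsilon_l,\epsilon_l]$.

\begin{theorem}\label{generic}
For every $N$ and every $\delta>0$, with probability at least
$1-\delta$ the model with potential $V_\theta$ satisfies
$$\EE\exp|\Tr P_l-\EE\Tr P_l|\le2\exp\frac{2^l}{\delta\epsilon_l}
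\qquad\text{for all }l.$$
Given any sequence of $N$, for almost every $\theta$ there is a
subsequence with the following properties.
\begin{enumerate}
\item In the decomposition of Proposition~\ref{phases}, almost every
phase has $C_\tau(P_l,P_l)<\infty$ for all $l$.
\item If the $P_l$ span the self-adjoint polynomials, then the model
is regular, and Theorem~\ref{regular} applies.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix all coordinates other than $\theta_l$, and let $m(s)$ be the
value of $\EE\tr P_l$ for $\theta_l=s$. This function on $\RR$ is
non-increasing, with values in $[-1,1]$. Put
$W_l=\Tr P_l-\EE\Tr P_l$. Multiplying the density by $e^{r\Tr P_l}$
amounts to replacing $\theta_l$ by $\theta_l-r/N$. Therefore
$$L_{l,N}:=\log\EE e^{W_l}+\log\EE e^{-W_l}
=N\int_0^1\Big(m\big(\theta_l-\tfrac rN\big)
-m\big(\theta_l+\tfrac rN\big)\Big)dr .$$
The integral of the right hand side over $\theta_l\in\RR$ is at most
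$\int_0^14r\,dr=2$. So the mean of $L_{l,N}$ over $\theta$ is at most
$1/\epsilon_l$, and the mean of
$L_N=\sum_l2^{-l}\epsilon_lL_{l,N}$ is at most $1$. Both logarithms
are non-negative, so $\EE e^{|W_l|}\le2e^{L_{l,N}}$. Markov's
inequality gives the first claim.

By Fatou's lemma, $\liminf L_N<\infty$ for almost every $\theta$.
Along a subsequence, each $W_l$ then has bounded exponential moments,
and a diagonal extraction gives (2). Suppose that
$C_\tau(P_l,P_l)=\infty$ for a set of phases of probability $c>0$. By
Theorem~\ref{main}(3) and dominated convergence we would have
$\limsup\mu_N(|W_l|\le L)\le1-c$ for every $L$, along the subsequence
of the decomposition. This contradicts tightness, and (1) follows.
\end{proof}

\section{Recovering a multi-matrix model from its fluctuations}

For one Hermitian matrix, Johansson's theorem provides an infinite
dimensional family of potentials with the same covariance. In this
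section we show that for several matrices there is no such family,
however small.

\begin{theorem}\label{rigid}
Let $d\ge2$, and let $V$ and $V'$ be polynomial potentials, both in
case \textup{(U)} or both in case \textup{(H)}. Suppose that each of
the two models is regular along some sequence of $N$, with limiting
covariances $\ff_2$ and $\ff_2'$. If there is a constant $c$ such
that
\begin{equation}\label{dominated}
\ff_2'(P,P)\le c\,\ff_2(P,P)\qquad
\text{for all self-adjoint }P\in\cP,
\end{equation}
then the two first order limits are equal, and $\mu_N=\mu_N'$ for
every $N$.
\end{theorem}

The idea is the following. When $d\ge2$, averaging over conjugations
turns any element into a scalar, exponentially fast. If the two laws
differ, this produces an element which is almost $1$ for one law and
almost $0$ for the other, while its derivatives grow only
polynomially. The two laws then behave like measures with disjoint
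supports, which is incompatible with (\ref{dominated}).

\begin{notation}
In case (U) let $\bS=\ZZ$, with counting measure, and
$u_j^s=X_j^s$. In case (H) let $\bS=\RR$, with Lebesgue measure, and
$u_j^s=e^{isX_j}\in\cA$. In both cases we have, for $t>0$,
\begin{equation}\label{duhamel}
\partial_ju_j^t=i\int_{[0,t)}u_j^s\otimes u_j^{t-s}\,ds .
\end{equation}
Let $\cG$ be the group of unitaries generated by the $u_j^s$,
$s\in\bS$. Its linear span is dense in $\cA$. We say that
$u_{j_1}^{s_1}\cdots u_{j_k}^{s_k}$ has length at most $\sum|s_l|$.
If $g\in\cG$ has length at most $L$, then by (\ref{duhamel})
$\partial_jg$ is an integral of tensors $a\otimes b$, with
$a,b\in\cG$ of length at most $L$, against a measure of total
variation at most $L$.
\end{notation}

We need four properties of solutions of the loop equation. For
self-adjoint variables the first two go back to Dabrowski \cite{Da},
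the third to Voiculescu \cite{Voi}, and the fourth to Mai, Speicher
and Weber \cite{MSW}. We include proofs that cover both of our cases.

\begin{lemma}\label{gap}
Let the law $\tau$ solve \textup{(\ref{loop})} for a polynomial $V$.
There is a constant $C$ such that the following hold for all
$x\in\cA$ and all $j$.
\begin{enumerate}
\item $\|A_jx\|_\tau+\|B_jx\|_\tau\le C\|x\|_\tau$.
\item $(d-1)\|x-\tau(x)\|_\tau\le C\sum_k\|[X_k,x]\|_\tau$.
\item $\int_\bS|\tau(xu_j^s)|^2ds\le C\|x\|_\infty^2$, where
$\|x\|_\infty$ is the operator norm on $L^2(\tau)$. The spectral
measure of $X_j$ has no atoms.
\item If $x\in\cP$ and $\|x\|_\tau=0$, then $x$ vanishes on every
$\Omega_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
1) We drop the index $j$ and write $\zeta=D_jV$. The loop equation
for a product $yx$ says that
\begin{equation}\label{adjoint}
\tau\big((By)x\big)=\tau\big(y(x\zeta-Ax)\big).
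\end{equation}
Let $\kappa=1$ in case (U) and $\kappa=0$ in case (H). Then
$$(\id\otimes\partial)\partial y-(\partial\otimes\id)\partial y
=i\kappa\,y_{(1)}\otimes1\otimes y_{(2)},$$
since both sides are derivations and agree on the generators. By
(\ref{loop}),
$$B(\zeta y)=(B\zeta)y+
(\tau\otimes\tau\otimes\id)(\partial\otimes\id)\partial y,$$
while $BBy=(\tau\otimes\tau\otimes\id)(\id\otimes\partial)\partial y$.
Hence $B(\zeta y-By)=(B\zeta)y-i\kappa By$. Now put $z=x\zeta-Ax$, so
that $z^*=\zeta x^*-B(x^*)$. From (\ref{adjoint}) we get
$$\|z\|_\tau^2=\tau\big(B(z^*)x\big)
=\tau\big((B\zeta)x^*x\big)-i\kappa\,\tau\big((Ax)^*x\big).$$
As $\zeta$ and $B\zeta$ are bounded, this gives
$\|Ax\|_\tau^2\le C\|x\|_\tau^2+2\|Ax\|_\tau\|x\|_\tau$. So $A$ is
bounded, and so is $B$, by taking adjoints.

2) Let $\tilde\partial_j$ be the derivation with
$\tilde\partial_jX_k=\delta_{jk}1\otimes1$, and let
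$\tilde B_j=(\tau\otimes\id)\tilde\partial_j$. This is $B_j$ in case
(H) and $-iX_j^*B_j$ in case (U), so it is bounded. Writing
$\tilde\partial_jx=a_j\otimes b_j$, we have
$$\sum_j(a_jX_j\otimes b_j-a_j\otimes X_jb_j)=x\otimes1-1\otimes x,$$
again because both sides are derivations which agree on the
generators. Furthermore
$$\tilde B_j(X_jx)=x+\tau(a_jX_j)b_j,\qquad
\tilde B_j(xX_j)=(\tilde B_jx)X_j+\tau(x).$$
These three identities combine to give
$$(d-1)(x-\tau(x))=\sum_j\big(\tilde B_j[X_j,x]-[X_j,\tilde B_jx]\big).$$
We may assume that $\tau(x)=0$. Multiply by $x^*$, apply $\tau$, and
move the second commutator onto $x^*$. Since $X_j$ is unitary or
self-adjoint, $\|[x^*,X_j]\|_\tau=\|[X_j,x]\|_\tau$, and the claim
follows from (1).

3) By (\ref{duhamel}) and (1),
$$\int_{[0,t)}|\tau(u_j^s)|^2ds
=\big|\tau\big((B_ju_j^t)u_j^{-t}\big)\big|\le C .$$
So the spectral measure of $X_j$ has a square integrable density
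$\rho$. The function $s\mapsto\tau(xu_j^s)$ is the Fourier transform
of a density bounded in modulus by $\|x\|_\infty\rho$. Now apply
Plancherel's theorem.

4) Let $\pi$ be the representation of $\cP$ on $L^2(\tau)$. Since
$\tau$ is a trace, $\|x\|_\tau=0$ means that $\pi(x)=0$. For such $x$
the loop equation for $yxz$ reduces to
$(\tau\otimes\tau)(y\cdot\partial_jx\cdot z)=0$. Therefore
$(\pi\otimes\pi)\partial_jx=0$. It follows that $\partial_j$, applied
in any tensor position, maps the kernel of $\pi^{\otimes k}$ into
that of $\pi^{\otimes(k+1)}$.

Let $H_1,\dots,H_d$ be bounded self-adjoint operators on $L^2(\tau)$.
Evaluate $x$ at $(e^{itH_j}\pi(X_j))_j$, respectively at
$\pi(X)+tH$. The result is an entire function of $t$. Its derivatives
at $0$ are obtained by inserting the $H_j$ into iterated derivatives
of $x$, so they all vanish. Hence $x$ vanishes on every tuple of
unitary, respectively bounded self-adjoint, operators on $L^2(\tau)$.
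This space is infinite dimensional by (3), so these tuples include an
infinite multiple of each point of $\Omega_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
Let $\tau$ and $\tau'$ be the two laws. By
Proposition~\ref{operator}, Lemma~\ref{gap} applies to both.

\emph{Step 1: a first order inequality.} Let $\xi$ be a polynomial
field. In the double trace term of $S_\xi$, write each trace as its
mean plus a centered part. By regularity,
$S_\xi-\Tr\Xi_\tau\xi$ differs from a constant by $o(1)$ in
$L^2(\mu_N)$. So (\ref{ibp}) gives
\begin{equation}\label{second}
\ff_2(\Xi_\tau\xi,P)=\la\xi,DP\ra_\tau ,
\end{equation}
and the same holds for the second model.

Let $\eta=D_1(X_1+X_1^*)$, and define a linear functional on $\cA$ by
$$\delta(x)=\tau'(\eta\,D_1x)=\tau'(\dot x).$$
Here $x\mapsto\dot x=x_{(1)}\eta x_{(2)}$ is the derivation obtained
by inserting $\eta$ into $\partial_1x$. The functional $\delta$
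vanishes on commutators. It is not zero, because
$\delta(X_1+X_1^*)=\tau'(\eta^2)>0$ by Lemma~\ref{gap}(3).

Apply (\ref{second}) in the second model to the field
$(\eta,0,\dots,0)$. With the Cauchy--Schwarz inequality and
(\ref{dominated}) we get $|\delta(P)|^2\le C\ff_2(P,P)$ for
self-adjoint $P$. Taking for $P$ the real part of $\Xi_\tau\xi$, and
using (\ref{second}) in the first model, we find
\begin{equation}\label{key}
|\delta(\Xi_\tau\xi)|^2\le C\,\|\xi\|_\tau\|K_\tau\xi\|_\tau .
\end{equation}
By continuity, and by splitting into real and imaginary parts, this
holds for all $\xi\in\cA^d$. For $\xi=(x,0,\dots,0)$ we have
\begin{equation}\label{expand}
\delta(\Xi_\tau\xi)=\delta(x\,D_1V)
-(\tau\otimes\delta+\delta\otimes\tau)(\partial_1x).
\end{equation}
We assume from now on that $\tau\ne\tau'$, and deduce that
$\delta=0$.

\emph{Step 2: separating the two laws.} Let $v_j=X_j$ in case (U). In
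case (H) let $v_j=e^{iX_j/R}$, where $R$ bounds the norms of the
$X_j$ in both laws. The joint functional calculus of left and right
multiplication by $X_j$ shows that
$\|[X_j,x]\|_\tau\le C\|[v_j,x]\|_\tau$. The map
$$Tx=\frac x2+\frac1{4d}\sum_j(v_jxv_j^*+v_j^*xv_j)$$
is a positive contraction on $L^2(\tau)$, and
$$\tau\big(x^*(x-Tx)\big)=\frac1{4d}\sum_j\|[v_j,x]\|_\tau^2 .$$
The same is true for $\tau'$. Since $d\ge2$, Lemma~\ref{gap}(2) gives
$\lambda<1$ such that, in both laws, $T$ has norm at most $\lambda$
on the orthogonal complement of the scalars.

Choose $g\in\cG$ with $\tau(g)\ne\tau'(g)$. For $n\ge1$ put
$$e=T^n\Big(\frac{g-\tau'(g)}{\tau(g)-\tau'(g)}\Big),\qquad
E=e^2,\qquad F=1-E .$$
These are linear combinations of elements of $\cG$ of length $O(n)$,
and the sums of the moduli of the coefficients are bounded uniformly
in $n$. We have $\|e-1\|_\tau+\|e\|_{\tau'}\le C\lambda^n$, and
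$\dot e$ has operator norm $O(n)$. As $\dot E=\dot ee+e\dot e$, it
follows that
\begin{equation}\label{small}
\|F\|_\tau+\|E\|_{\tau'}+\|\dot E\|_{\tau'}\le Cn\lambda^n .
\end{equation}

\emph{Step 3: testing the inequality.} Let $p,q,r\in\cG$ have length
at most $2n^6$. We call a quantity \emph{negligible} if it is
$O(n^k\lambda^{n/2})$ for some $k$, uniformly in $p,q,r$. Put
$$x=p\,E\,q\,F\,r,\qquad \xi=(x,0,\dots,0).$$
Each differentiation of such an expression costs only a power of $n$.
So $\|K_\tau\xi\|_\tau$ grows at most polynomially, whereas
$\|\xi\|_\tau\le Cn\lambda^n$. By (\ref{key}), the left hand side of
(\ref{expand}) is negligible.

By (\ref{small}), among the products occurring below, $\tau$ is
negligible on each one with a factor $F$, and $\delta$ is negligible
on each one with a factor $E$. In particular $\delta(x\,D_1V)$ is
negligible. Next,
\begin{multline*}
\partial_1x=\partial_1p\cdot EqFr+p\cdot\partial_1E\cdot qFr
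+pE\cdot\partial_1q\cdot Fr\\
-pEq\cdot\partial_1E\cdot r+pEqF\cdot\partial_1r .
\end{multline*}
The first three terms have a factor $F$ in the right leg, and the
last two have a factor $E$ in the left leg. So $\delta\otimes\tau$ is
negligible on all five. For $\tau\otimes\delta$, the first and the
last term are negligible. In the other three we may replace $E$ by
$1$ in the left leg, and $F$ by $1$ in the right leg. With the
notation
$$\Lambda_n(p,r)=(\tau\otimes\delta)(p\cdot\partial_1E\cdot r),$$
we have shown that, up to a negligible error,
\begin{equation}\label{inner}
(\tau\otimes\delta)(p\cdot\partial_1q\cdot r)
=\Lambda_n(pq,r)-\Lambda_n(p,qr).
\end{equation}

\emph{Step 4: using the second variable.} Fix $p,r\in\cG$, and let
$s\in\bS\cap[0,n^6)$. Apply (\ref{inner}) to the triple
$(p,u_2^s,u_2^{-s}r)$. Since $\partial_1u_2^s=0$, the difference
between $\Lambda_n(p,r)$ and $\Lambda_n(pu_2^s,u_2^{-s}r)$ is
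negligible, uniformly in $s$.

Write $\partial_1E=\int a\otimes b\,dm$, where $a,b\in\cG$ have
length $O(n)$ and $m$ has total variation $O(n)$. Using
$\partial_1u_2^{-s}=0$ once more, we have
$|\delta(bu_2^{-s}r)|\le Cn$ for all $s$. Therefore
$$|\Lambda_n(pu_2^s,u_2^{-s}r)|\le Cn\int|\tau(apu_2^s)|\,d|m| .$$
By Lemma~\ref{gap}(3) and the Cauchy--Schwarz inequality, the average
of $|\tau(apu_2^s)|$ over $s\in[0,n^6)$ is at most $Cn^{-3}$. Hence
$\Lambda_n(p,r)=O(1/n)$.

Now let $n\to\infty$ in (\ref{inner}), with $p,q,r$ fixed. We obtain
$(\tau\otimes\delta)(p\cdot\partial_1q\cdot r)=0$ for all
$p,q,r\in\cG$, and by continuity for all $p,q,r\in\cA$. The choice
$p=1$, $q=X_1$ gives $\delta=0$. This contradiction proves that
$\tau=\tau'$.

Finally, the two loop equations now give $\|D_jV-D_jV'\|_\tau=0$ for
all $j$. By Lemma~\ref{gap}(4), $\Tr(V-V')$ has zero gradient on the
connected manifold $\Omega_N$. So it is constant, and
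$\mu_N=\mu_N'$.
\end{proof}

Independent Gaussian matrices and independent Haar unitaries have
second order limit distributions \cite{MS,MSS}. We can thus answer
the question from which we started.

\begin{corollary}
Let $d\ge2$. If a model \textup{(\ref{model})} with a polynomial
potential has the same limiting fluctuations as $d$ independent GUE
matrices, or as $d$ independent Haar unitaries, then it is that
ensemble.
\end{corollary}

\begin{thebibliography}{MSW}

\bibitem[BDE]{BDE} G. Bonnet, F. David and B. Eynard, Breakdown of
universality in multi-cut matrix models, \emph{J. Phys. A}
\textbf{33} (2000).

\bibitem[BG]{BG} G. Borot and A. Guionnet, Asymptotic expansion of
$\beta$ matrix models in the multi-cut regime, \emph{Forum Math.
Sigma} \textbf{12} (2024).

\bibitem[BGK]{BGK} G. Borot, A. Guionnet and K. Kozlowski, Large-$N$
asymptotic expansion for mean field models with Coulomb gas
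interaction, \emph{Int. Math. Res. Not.} (2015).

\bibitem[BH]{BH} P. Bourgade and J. Huang, Loop equations
characterize random matrix statistics, arXiv:2607.07617.

\bibitem[Da]{Da} Y. Dabrowski, A note about proving non-$\Gamma$
under a finite non-microstates free Fisher information assumption,
\emph{J. Funct. Anal.} \textbf{258} (2010).

\bibitem[DS]{DS} P. Diaconis and M. Shahshahani, On the eigenvalues
of random matrices, \emph{J. Appl. Probab.} \textbf{31A} (1994).

\bibitem[EM]{EM} A. El Alaoui and A. Montanari, An
information-theoretic view of stochastic localization, \emph{IEEE
Trans. Inform. Theory} \textbf{68} (2022).

\bibitem[GM1]{GM} A. Guionnet and E. Maurel-Segala, Second order
asymptotics for matrix models, \emph{Ann. Probab.} \textbf{35}
(2007).

\bibitem[GM2]{GM2} A. Guionnet and E. Maurel-Segala, Matrix models at
low temperature, arXiv:2210.05239.

\bibitem[GN]{GN} A. Guionnet and J. Novak, Asymptotics of unitary
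multimatrix models: the Schwinger--Dyson lattice and topological
recursion, \emph{J. Funct. Anal.} \textbf{268} (2015).

\bibitem[HS]{HS} B. Helffer and J. Sj\"ostrand, On the correlation
for Kac-like models in the convex case, \emph{J. Stat. Phys.}
\textbf{74} (1994).

\bibitem[Je]{Je} D. Jekel, Free information geometry and the model
theory of noncommutative stochastic processes, arXiv:2604.12212.

\bibitem[JNP]{JNP} D. Jekel, E. A. Nikitopoulos and F. Parraud,
Asymptotic expansion for transport maps between laws of multimatrix
models, arXiv:2604.03213.

\bibitem[Jo]{J} K. Johansson, On fluctuations of eigenvalues of
random Hermitian matrices, \emph{Duke Math. J.} \textbf{91} (1998).

\bibitem[KV]{KV} C. Kipnis and S. R. S. Varadhan, Central limit
theorem for additive functionals of reversible Markov processes and
applications to simple exclusions, \emph{Comm. Math. Phys.}
\textbf{104} (1986).

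\bibitem[LLW]{LLW} G. Lambert, M. Ledoux and C. Webb, Quantitative
normal approximation of linear statistics of $\beta$-ensembles,
\emph{Ann. Probab.} \textbf{47} (2019).

\bibitem[MSW]{MSW} T. Mai, R. Speicher and M. Weber, Absence of
algebraic relations and of zero divisors under the assumption of full
non-microstates free entropy dimension, \emph{Adv. Math.}
\textbf{304} (2017).

\bibitem[M\'SS]{MSS} J. A. Mingo, P. \'Sniady and R. Speicher, Second
order freeness and fluctuations of random matrices: II. Unitary
random matrices, \emph{Adv. Math.} \textbf{209} (2007).

\bibitem[MS]{MS} J. A. Mingo and R. Speicher, Second order freeness
and fluctuations of random matrices: I. Gaussian and Wishart matrices
and cyclic Fock spaces, \emph{J. Funct. Anal.} \textbf{235} (2006).

\bibitem[Pa]{Pa} D. Panchenko, \emph{The Sherrington--Kirkpatrick
Model}, Springer, 2013.

\bibitem[PS]{PS} F. Parraud and K. Schnelli, The free energy of
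matrix models, \emph{Probab. Theory Related Fields} \textbf{193}
(2025).

\bibitem[Ra]{Rad} F. R\u{a}dulescu, Combinatorial aspects of Connes's
embedding conjecture and asymptotic distribution of traces of
products of unitaries, in \emph{Operator Theory 20}, Theta,
Bucharest, 2006.

\bibitem[RS]{RS} M. Reed and B. Simon, \emph{Methods of Modern
Mathematical Physics II: Fourier Analysis, Self-Adjointness},
Academic Press, 1975.

\bibitem[Sh]{Sh} M. Shcherbina, Fluctuations of linear eigenvalue
statistics of $\beta$ matrix models in the multi-cut regime,
\emph{J. Stat. Phys.} \textbf{151} (2013).

\bibitem[Vo]{Voi} D. Voiculescu, The analogues of entropy and of
Fisher's information measure in free probability theory V:
Noncommutative Hilbert transforms, \emph{Invent. Math.} \textbf{132}
(1998).

\end{thebibliography}
\end{document}
```

Correction: in the proof of Proposition 3.3, `\epsil` should read `\epsilon^{-1}`, so the displayed bound is $\sum_w|c_w|\,|w|\,R^{|w|}\le\epsilon^{-1}\|x\|_{Re^\epsilon}$.
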